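\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\gs}{\gamma_\ast}
\newcommand{\un}{\mathbf 1}
\newcommand{\Sing}{\mathbf S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}

\title{\bfseries Blow-up and optimal partial regularity for the space-homogeneous Landau equation with bounded measurable kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the space-homogeneous Landau equation with a very soft potential, $\gamma\in[-3,-2)$, when the collision kernel is multiplied by a symmetric measurable function lying between two positive constants. The conservation laws, the H-Theorem and the equilibria are unchanged. We prove two results. First, classical solutions with smooth data can blow up in finite time, on a Cantor set of dimension arbitrarily close to $|\gamma+2|$. Thus the Guillen--Silvestre regularity theorem has no counterpart of De Giorgi--Nash type, for any very soft potential. Second, the singular set has parabolic dimension at most $|\gamma+2|$. This exponent is therefore optimal, and it replaces the exponent $\frac72|\gamma+2|$ of Golse, Imbert, Ji and Vasseur. The upper bound also holds for plasmas made of several species with arbitrary masses and charges.
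\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem and the main results}

Let $\gamma\in[-3,-2)$, where $\gamma=-3$ is the Coulomb case, and set
\[
\gs:=|\gamma+2|\in(0,1],\qquad a(z):=|z|^{\gamma+2}\Pi(z),\qquad \Pi(z):=I-\frac{z\otimes z}{|z|^2}.
\]
We write $f=f(t,v)$ and $f_*=f(t,w)$, and consider on $\R^3$ the equation
\begin{equation}\label{e:landau}
\partial_tf=Q_k(f):=\nabla\cdot\int_{\R^3}k(t,v,w)\,a(v-w)\big(f_*\nabla f-f\,\nabla f_*\big)\dd w,
\end{equation}
where $k$ is measurable and
\begin{equation}\label{e:k}
k(t,v,w)=k(t,w,v),\qquad 1\le k\le\Lambda .
\end{equation}
For $k\equiv1$ this is Landau's equation. For every $k$, mass, momentum and energy are conserved, and $\int f\ln f$ decreases at the rate
\[
D_k(f):=\tfrac12\iint k\,ff_*\,a(v-w):(\nabla\ln f-\nabla\ln f_*)^{\otimes2}\dd v\dd w,\qquad D_1\le D_k\le\Lambda D_1 .
\]
The equilibria are the Maxwellians, and the class \eqref{e:k} is invariant under both scalings of the Landau equation. Equation \eqref{e:landau} is related to Landau's equation as parabolic equations with measurable coefficients are related to the heat equation.

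For very soft potentials, mass, energy and entropy are supercritical quantities. Much work has gone into finding how much regularity they yield when combined with ellipticity. Golse, Imbert, Ji and Vasseur \cite{GIJV} proved in this way, for $k\equiv1$, that the singular set has parabolic dimension at most $\frac72\gs$. Guillen and Silvestre \cite{GS} ruled out blow-up by another route, the decay of the Fisher information, which requires a precise bound on the derivative of the kernel. It is natural to ask whether regularity is in fact a consequence of the thermodynamic and parabolic structure alone and, if it is not, how large a singular set this structure allows. We answer both questions.

A \emph{classical solution} on $[0,T)$ is a continuous distributional solution with the following properties. It has finite mass and energy, it is positive for $t>0$, and it is bounded on $[0,T']\times\R^3$ for each $T'<T$. It is $C^1$ in $t$ and $C^2$ in $v$ outside a locally finite subset of times in $[0,T)$. Finally, it satisfies the conservation laws and
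\begin{equation}\label{e:H}
\int f\ln f(t)\dd v+\int_0^tD_k(f)\dd t'\le\int f\ln f(0)\dd v .
\end{equation}
Following Villani \cite{V}, a nonnegative distributional solution satisfying the conservation laws and \eqref{e:H} is called an \emph{H-solution}.

\begin{defn}
Let $f$ be a solution on $[0,T)$. A point $(t_0,v_0)$ with $0<t_0\le T$ is \emph{singular} if there is no neighborhood $V$ of it such that $f\in L^\infty_tL^2_v(V\cap\{t<T\})$. The set of such points is $\Sing[f]$.
\end{defn}

A solution is unbounded near each singular point. The space $L^2$ is subcritical, since the critical exponent is $3/(5+\gamma)\le3/2$. We use it instead of $L^\infty$ because, for measurable $k$, the drift created by distant particles is only known to be square integrable in time. Below, $\dim$ is the Hausdorff dimension for the distance $|t-t'|^{1/2}+|v-v'|$.

\begin{thmA}
Let $\gamma\in[-3,-2)$ and $0<d<\gs$. There exist $\Lambda,T\in(0,\infty)$, a kernel $k$ satisfying \eqref{e:k}, and a classical solution $f$ of \eqref{e:landau} on $[0,T)$ with $f(0)\in C^\infty_c(\R^3)$, such that
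\[
\Sing[f]\supset\{T\}\times\mathcal C\quad\text{for a compact set $\mathcal C$ of Hausdorff dimension at least }d .
\]
If $\gamma=-3$, then $\|f(t)\|_{L^\infty}\le C/(T-t)$. Given $1\le p<3/(5+\gamma)$, one may instead take for $f(0)$ a Schwartz function arbitrarily close to a Maxwellian in $L^p$, with $\Lambda$ independent of the distance.
\end{thmA}

The second result says that nothing worse can happen. We prove it for mixtures with masses $m_1,\dots,m_S>0$:
\begin{equation}\label{e:mix}
\partial_tf_i=\sum_{j=1}^S\frac1{m_i}\nabla\cdot\int k_{ij}(t,v,w)\,a(v-w)\Big(\frac{f_j(w)}{m_i}\nabla f_i(v)-\frac{f_i(v)}{m_j}\nabla f_j(w)\Big)\dd w ,
\end{equation}
where $k_{ij}(t,v,w)=k_{ji}(t,w,v)\in[1,\Lambda]$. The definitions above carry over, with the total momentum, energy and entropy. Equation \eqref{e:landau} is the case $S=1$, $m_1=1$.

\begin{thmB}
Let $\gamma\in[-3,-2)$.
\begin{enumerate}
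\item[(i)] Every classical solution of \eqref{e:mix} on $[0,T)$ satisfies $\dim\Sing[f]\le\gs$.
\item[(ii)] For all nonnegative data with finite mass, energy and entropy, \eqref{e:mix} has a global H-solution with $\dim\Sing[f]\le\gs$. Every limit of Villani's approximation scheme has this property.
\end{enumerate}
\end{thmB}

By Theorem A, no smaller number than $\gs$ works for all $\Lambda$. In the Coulomb case the optimal exponent is thus $1$, as in the theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}. A physical plasma corresponds to \eqref{e:mix} with $\gamma=-3$ and constant $k_{ij}$.

\begin{corC}
Let $\gamma=-3$, and let the masses $m_i$ and the constants $k_{ij}=k_{ji}$ be arbitrary positive numbers. For all nonnegative data with finite mass, energy and entropy, \eqref{e:mix} has a global H-solution which is locally H\"older continuous, and smooth in $v$, outside a closed subset of $(0,\infty)\times\R^3$ of dimension at most $1$.
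\end{corC}

These results have the following limits. The kernel in Theorem A depends on time, is not a function of $v-w$ alone, and has a large constant $\Lambda$. We do not know whether blow-up is possible for a kernel $k(|v-w|)$. We also do not decide whether the exceptional set in Corollary C is empty.

\subsection{Earlier results and related works}

\paragraph{Entropy and ellipticity.} Desvillettes \cite{D} showed that $D_1$ controls a weighted Fisher information. Silvestre \cite{S} obtained upper bounds from macroscopic quantities for moderately soft potentials, and conditional bounds for very soft ones. Golse, Gualdani, Imbert and Vasseur \cite{GGIV} bounded by $1/2$ the dimension of the set of singular times in the Coulomb case. The closest work to Theorem B is \cite{GIJV}. We borrow its plan, namely a local mass estimate, a De Giorgi iteration on truncated entropies, and a covering argument. The proofs there differentiate the kernel twice.

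\paragraph{The Fisher information.} The theorem of \cite{GS} covers kernels $\alpha(|z|)|z|^2\Pi(z)$ with $r|\alpha'(r)|\le\sqrt{19}\,\alpha(r)$. For extensions to rough data and smoothing estimates with $k\equiv1$, see \cite{GGL,DGGL,Ji,Xu}. The method was adapted to mixtures in \cite{JWY,Zhu}. To our knowledge, global regularity for Coulomb mixtures with arbitrary masses is open.

\paragraph{Blow-up.} Chen \cite{Chen} proved blow-up when the reaction term in the nondivergence form of the equation is multiplied by a constant larger than $1$. That equation does not conserve mass. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{B} constructed implosions for the inhomogeneous equation with $\gamma>\sqrt3$. Golding, Henderson and Silvestre \cite{GHS} showed that this mechanism is unavailable in the Coulomb case.

\paragraph{The Navier--Stokes analogy.} Theorem A plays the role of Scheffer's examples \cite{Sch}, which show that the exponent in \cite{CKN} is optimal for the Navier--Stokes inequality. Like those examples and Tao's averaged equation \cite{Tao}, it rests on a configuration that reproduces itself at a smaller scale. The mechanism here is thermodynamic. It is a version of the ``dimple'' technique of atomic physics \cite{P,SK}, in which a small deep well added to a trap raises the phase-space density.

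\subsection{Main steps in the proofs of Theorems A and B}

Suppose that $k$ is very large on $U\times U$ for a connected open set $U$. Then $f|_U$ relaxes to the function $e^{\alpha+\xi\cdot v-\beta|v|^2}\un_U$ with the same mass, momentum and energy, before anything happens elsewhere. We start with two narrow beams at $\pm e_1$. We take for $U$ a spherical shell whose inner boundary touches the beams, joined by thin necks to tiny pockets near the origin. As the beams spread through the shell they gain energy, so some mass must fall into the pockets. The key fact, Lemma \ref{l:gauss}, is that this mass depends only logarithmically on the volume of the pockets.

We choose as pockets about $\rho^{-s}/|\ln\rho|$ copies of the initial pair of beams, shrunk by a factor $\rho$. Each copy then receives a mass close to $\rho^s$. A mass $M$ at scale $r$ produces a diffusion of size $Mr^{-\gs}$. Hence, when $s<\gs$, each copy dominates everything left behind, and the operation can be repeated in a geometrically shorter time.

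For Theorem B, consider a point where the dissipation in the parabolic cylinder of size $r$ is at most $r^\sigma$, with $\sigma>\gs$. We estimate the local mass and the long-range part of the diffusion together, by induction on scales. The long-range part then stays bounded, which removes the loss in \cite{GIJV}. In the De Giorgi iteration, the rough drift produces a term with no superlinear gain. We absorb it by letting the levels tend to infinity and inserting an exponential weight in time.

\subsection{Outline of this article}

Section \ref{s:cell} describes the set $U$ and its equilibria. Theorem A is proved in Section \ref{s:blow}. Section \ref{s:partial}, which is independent of the previous two, contains the proofs of Theorem B and Corollary C. Standard existence results are collected in the appendix.

\paragraph{Notation.} We set $Q_r(t,v)=(t-r^2,t]\times B_r(v)$ and omit the center when it is the origin. Further, $\langle v\rangle=(1+|v|^2)^{1/2}$ and
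\[
h(x)=x\ln x-x+1,\qquad q=\tfrac{11}{10},\qquad \cP(f)=\sup_v\int\langle v-w\rangle^{-\gs}f(w)\dd w .
\]
The Landau operator reads $Q_1(f)=\bar A:\nabla^2f+\bar cf$, where $\bar A=a*f$, $\bar b=\nabla\cdot\bar A$ and $\bar c=-\nabla\cdot\bar b\ge0$. These coefficients satisfy
\begin{equation}\label{e:coef}
|\bar A|+|\bar b|+\bar c\le C\big(\|f\|_{L^\infty}+\cP(f)\big).
\end{equation}

\paragraph{Constants.} An absolute constant depends only on $\gamma$. In Sections \ref{s:cell} and \ref{s:blow} we fix $s\in(d,\gs)$. We then choose, in this order, the ratio $\rho$, the set $U$, a duration $\tau$, a bound $K$ and a small number $\eps$.

\section{Thermalization in one cell}\label{s:cell}

\subsection{Beams, pockets and necks}

For small $\rho>0$, let
\[
\lambda=\ln(1/\rho),\qquad\delta=\lambda^{-2},\qquad\bar\rho=\rho^{1-s},\qquad P=B_\delta(e_1)\cup B_\delta(-e_1),\qquad G=\un_P/|P| .
\]

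\begin{defn}\label{d:charged}
A function $f\ge0$ is \emph{charged at the origin} if $f\le1$ on $B_{1/2}$ and $\|f-mG\|_{L^q(B_4)}\le\delta$ for some $m\in[\frac12,2]$. It is charged at $c$ if $f(c+\cdot)$ is charged at the origin.
\end{defn}

Fix $H=H(\rho)$ such that $\int_{B_4}h(f)\le H-1$ for all such $f$.

We define one cell for each of the finitely many integers $N$ such that
\[
\bar m_N:=(3-s)\lambda N\rho^s\in[\tfrac13,3].
\]
For small $\rho$, these integers exceed $N_0:=\lceil\rho^{-d}\rceil$. Put $c_j=10j\rho\,e_3$ for $1\le j\le N$, and note that $B_{5\rho}(c_j)\subset B_{\bar\rho}$. The open set $U=U_N\subset B_2$ is the union of:
\begin{itemize}
\item the \emph{shell} $O=\{1-\delta<|v|<2\}$, which contains $P$;
\item the \emph{pockets} $c_j+\rho P$, for $1\le j\le N$;
\item the \emph{necks}, which are $2N$ thin open ellipsoids with major axes $[c_j\pm\rho e_1,\,c_j\pm\frac32e_1]$.
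\end{itemize}
We take the necks so thin that any $g$ with $\int_Uh(g)\le H$ has mass at most $\rho^3$ in their union. The set $U$ is connected. The necks and the pockets lie in $\{|v_1|>\frac34\rho\}$, so
\begin{equation}\label{e:gap}
\dist\big(B_{\rho/2}(c_j),U\big)\ge\rho/4 .
\end{equation}

Each of the smooth domains composing $U$ is of the form $\{p>0\}$, for a polynomial $p$ whose gradient does not vanish on the boundary. Let $\chi$ be the sum of the functions $p_+^{3/2}$, normalized so that $\max\chi=1$. Then $\chi\in C^{1,1/2}(\R^3)$ and $\{\chi>0\}=U$.

\begin{lemma}\label{l:sob}
For $u\in C^1(\overline U)$ we have $\|u\|_{L^{12/5}(U)}^2\le C_U\int_U(\chi|\nabla u|^2+u^2)$.
\end{lemma}

\begin{proof}
It suffices to treat one of the smooth domains. Let $\ell$ be the distance to its boundary, so that $\chi\ge c\,\ell^{3/2}$. The right-hand side controls $\int\ell^{-1/2}u^2$ by Hardy's inequality in the normal direction, which needs no boundary condition because $3/2>1$. It then controls $\|\ell^{3/4}u\|_{L^6}^2$ by Sobolev's inequality. Finally,
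\[
\int|u|^{12/5}\le\Big(\int\ell^{-1/2}u^2\Big)^{9/10}\Big(\int\ell^{9/2}u^6\Big)^{1/10}.\qedhere
\]
\end{proof}

\subsection{Equilibria of a cell}

Let $\cF=\cF_N$ be the set of $g\ge0$ on $U$ such that
\begin{equation}\label{e:F}
\int_Uh(g)\le H,\qquad\Big|\int_Ug-\bar m_N\Big|+\Big|\int_Uvg\Big|+\Big|\int_U(|v|^2-1)g\Big|\le C_0\delta .
\end{equation}
To a function $f$ charged at the origin we attach an $N$ with $|\bar m_N-m|\le\delta$. We fix the absolute constant $C_0$ so that $f|_U$ then satisfies \eqref{e:F} with $H-1$ and $C_0/2$ in place of $H$ and $C_0$.

Let $\cG$ be the set of functions $E(v)=e^{\alpha+\xi\cdot v-\beta|v|^2}$, with $\alpha,\beta\in\R$ and $\xi\in\R^3$, whose restriction to $U$ belongs to $\cF$.

\begin{lemma}[Mass in the pockets]\label{l:gauss}
If $\rho$ is small enough, every $E\in\cG$ satisfies $|\xi|\le1$, $0<\beta\le4\lambda$ and
\begin{equation}\label{e:gauss}
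\big|\rho^{3-s}|P|\,E-m'\big|\le C\bar\rho\quad\text{on }B_{\bar\rho},
\end{equation}
for some $m'\in[\frac12,2]$ and an absolute constant $C$.
\end{lemma}

\begin{proof}
We argue along an arbitrary sequence $\rho\to0$, with arbitrary choices of $N$ and $E$. Let $M$ be the mass of $E$ in the shell and $M'$ its mass in the pockets. Then $M+M'=\bar m_N+O(\delta)$.

The function $x=|v|^2-(1-\delta)^2$ lies in $[0,4]$ on the shell and equals $-1+O(\delta)$ on the pockets. Since $\int_UxE=O(\delta)$, we get
\begin{equation}\label{e:energy}
\int_OxE=M'+O(\delta).
\end{equation}
In particular $M'\le4M+O(\delta)$, so $M\ge1/16$.

Next, \eqref{e:F} gives $|\int_OvE|=O(\delta)$. On the sphere of radius $r$, the mean of $v\cdot\xi/|\xi|$ for the weight $e^{\xi\cdot v}$ is $rL(r|\xi|)$. Here $L(y)=\coth y-1/y$ is increasing, with $L(y)\sim y/3$ at $0$. Hence $|\xi|=O(\delta)$.

Let $Z(\beta)=\int_Oe^{-\beta x}\dd v$, and let $\bar x(\beta)=-Z'(\beta)/Z(\beta)$ be the corresponding mean of $x$. It is nonincreasing in $\beta$. The pockets have total volume $V=N\rho^3|P|$, and $\ln V\sim-(3-s)\lambda$. From \eqref{e:energy} and the formula for $E$,
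\begin{equation}\label{e:two}
\frac{M'}M=\bar x(\beta)+O(\delta),\qquad\frac{M'}M=(1+O(\delta))\,\frac{Ve^{\beta(1+O(\delta))}}{Z(\beta)} .
\end{equation}
Suppose that $\beta$ is bounded above along a subsequence. Then the first expression is bounded below by a positive number, while the second tends to $0$. This is impossible, so $\beta\to+\infty$.

It follows that $Z(\beta)\sim2\pi/\beta$, $\bar x(\beta)\sim1/\beta$ and $M'/M\to0$. The second relation in \eqref{e:two} becomes
\[
\ln(M'/M)=(1+o(1))\beta-(3-s+o(1))\lambda .
\]
This forces $\beta\le4\lambda$, so $\delta=o(1/\beta)$ and $M'/M\sim1/\beta$. The left-hand side is therefore $o(\beta)$, and $\beta\sim(3-s)\lambda$. We conclude that
\[
M'\sim\frac{\bar m_N}{(3-s)\lambda}=N\rho^s .
\]
On $B_{\bar\rho}$ we have $E=e^\alpha(1+O(\bar\rho))$, so also $M'\sim N\rho^3|P|e^\alpha$. Thus $m':=\rho^{3-s}|P|e^\alpha$ tends to $1$, and \eqref{e:gauss} follows.
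\end{proof}

\subsection{Diffusion and dissipation in a cell}

Let $a_0(z)=|z|^2I-z\otimes z$. For the kernel $k=\chi(v)\chi(w)|v-w|^{-\gamma}$, the collision operator is
\[
Q^\chi(g)=\nabla\cdot\big(\chi\,(A[g]\nabla g-b[g]\,g)\big),
\]
where
\[
A[g](v)=\int\chi(w)a_0(v-w)g(w)\dd w,\qquad b[g](v)=-\int\nabla_w\cdot\big(\chi(w)a_0(v-w)\big)g(w)\dd w .
\]
This operator vanishes outside $U$, and it conserves mass, momentum and energy. Its entropy dissipation is
\[
D^\chi(g)=\int\chi\,(A[g]\nabla g-b[g]g)\cdot\nabla\ln g=2\iint\chi\chi_*\big|(v-w)\times(u_*\nabla u-u\nabla u_*)\big|^2,\qquad u=\sqrt g .
\]
The set $\cF$ is weakly compact in $L^1(U)$. On it, $A[g](v)y\cdot y=\int\chi_*g_*|(v-w)\times y|^2\dd w$ is positive for $|y|=1$, and jointly continuous in $(g,v,y)$. Hence there is $C_U$, depending only on $\rho$ and $U$, such that
\begin{equation}\label{e:ell}
A[g]\ge C_U^{-1}I,\qquad|A[g]|+|b[g]|\le C_U\qquad\text{on $B_2$, for all }g\in\cF .
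\end{equation}

\begin{lemma}[Dissipation away from equilibrium]\label{l:rigid}
There is $\eta>0$ such that every positive $g\in\cF\cap C^1(\overline U)$ with $D^\chi(g)\le\eta$ satisfies $\dist_{L^q(U)}(g,\cG)<\rho^2$.
\end{lemma}

\begin{proof}
Let $g_n=u_n^2$ be such functions with $D^\chi(g_n)\to0$. By \eqref{e:ell}, $\int\chi|\nabla u_n|^2$ is bounded. By Lemma \ref{l:sob}, $g_n$ is bounded in $L^{6/5}(U)$. Along a subsequence, $u_n\to u$ weakly in $H^1_{\rm loc}(U)$ and $g_n\to u^2$ in $L^q(U)$. Then $u^2\in\cF$, $\sqrt\chi\,\nabla u\in L^2(U)$, and
\[
a_0(v-w)(u_*\nabla u-u\nabla u_*)=0\quad\text{a.e. in }U\times U .
\]
Multiply by $\chi_*u_*$ and integrate in $w$. This gives $A[u^2]\nabla u=uY$ for a polynomial vector field $Y$. So $u$ is smooth in $U$, and it is positive because $U$ is connected.

The function $\phi=\ln u$ satisfies $(v-w)\times(\nabla\phi(v)-\nabla\phi(w))=0$. Letting $w\to v$ shows that $\nabla^2\phi(v)$ is a multiple of the identity. By the symmetry of third derivatives, the multiple is constant. Thus $u^2\in\cG$, which proves the lemma.
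\end{proof}

We take $\eta$ and $C_U$ valid for all the admissible $N$, and set $\tau=1+H/\eta$.

\section{Construction of a singular solution}\label{s:blow}

\subsection{One generation}

Let $f_0\ge0$ be continuous with finite mass and energy, and let $\mathcal Z\subset\R^3$ be finite and nonempty. We say that $(f_0,\mathcal Z)$ is a \emph{$K$-configuration} if:
\begin{itemize}
\item $\|f_0\|_{L^\infty}\le K$ and $\cP(f_0)\le K$;
\item the points of $\mathcal Z$ are at mutual distance at least $10$;
\item $f_0$ is charged at each point of $\mathcal Z$.
\end{itemize}

\begin{prop}\label{p:gen}
Let $\rho$ be small enough, and then $K$ large enough. There is $\eps\in(0,1)$ with the following property. For every $K$-configuration $(f_0,\mathcal Z)$, there are a symmetric kernel with $\eps\le k\le65$ and a classical solution of $\partial_tf=Q_k(f)$ on $[0,\tau]$, with $f(0)=f_0$ and $f\le2K$, such that
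\[
f_1(v):=\rho^{3-s}f(\tau,\rho v),\qquad\mathcal Z_1:=\big\{(c+c_j)/\rho:\ c\in\mathcal Z,\ 1\le j\le N_0\big\}
\]
is again a $K$-configuration.
\end{prop}

It is essential that $\eps$ depends neither on the number of cells nor on the total mass.

\begin{proof}
At each $c\in\mathcal Z$ we place the translated cell $U_c$ attached to $f_0(c+\cdot)$, with its weight $\chi_c$ and its set of equilibria $\cG_c$. We take
\[
k(t,v,w)=\eps+\sum_{c\in\mathcal Z}\un_{t<t_c}\,\chi_c(v)\chi_c(w)|v-w|^{-\gamma},
\]
so that the equation is
\begin{equation}\label{e:gen}
\partial_tf=\eps\,Q_1(f)+\sum_{c\in\mathcal Z}\un_{t<t_c}\,Q^{\chi_c}(f).
\end{equation}
Here $t_c$ is the first time at which $\dist_{L^q(U_c)}(f(t),\cG_c)\le\rho^2$. More precisely, we solve the equation by Lemma \ref{l:local} until one of the cells meets this condition, switch that cell off, and restart.

We work on an interval $[0,t^*]\subset[0,\tau]$ on which
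\begin{equation}\label{e:boot}
\|f(t)\|_{L^\infty}\le4K,\qquad\cP(f(t))\le2C_*K,
\end{equation}
where the absolute constant $C_*\ge1$ comes from Step 3. In Steps 2 and 3 we improve both bounds by a factor $2$. By Lemma \ref{l:local}, the solution then exists on $[0,\tau]$ and satisfies the improved bounds there.

Constants $C_K$ may depend on all the parameters except $\eps$, and $o(1)$ refers to $\eps\to0$. Let $\theta=\eps^{1/4}$, and let $U^\theta$ be the $\theta$-neighborhood of $U$. Note that $|U^\theta\setminus U|=o(1)$. When we study a single cell, we translate its center to the origin.

\paragraph{Step 1: almost conserved quantities.} Let $0\le\zeta\le1$ be equal to $1$ near $\overline U$ and supported in $U^\theta$, with $\|\zeta\|_{C^2}\le C\theta^{-2}$. For a convex function $\Psi$ and a smooth $\phi$, we have $\Psi'(f-\phi)\bar A:\nabla^2(f-\phi)\le\bar A:\nabla^2\Psi(f-\phi)$. We integrate by parts twice, and use \eqref{e:coef} and \eqref{e:boot}, to get
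\begin{equation}\label{e:slow}
\eps\int\zeta\,\Psi'(f-\phi)\,Q_1(f)\le C_K\eps\theta^{-2}=o(1).
\end{equation}
This holds for $\Psi=h$ and $\phi=0$. It also holds for $\Psi=|\cdot|^q$ and $\phi\in\cG$, since $\cG$ is bounded in $C^2(B_4)$ by Lemma \ref{l:gauss}.

Testing \eqref{e:gen} with $\zeta$, $\zeta v$ and $\zeta|v|^2$ shows in the same way that the mass, momentum and energy in $U$ change by $o(1)$. Using \eqref{e:slow} with $\Psi=h$, we obtain for small $\eps$
\begin{equation}\label{e:step1}
f(t)|_U\in\cF,\qquad\int_0^{t\wedge t_c}D^\chi(f)\dd t'\le H .
\end{equation}

\paragraph{Step 2: the pointwise bound.} Let $v_0$ be at distance at least $\theta$ from all the cells. In $B_\theta(v_0)$ we have $\partial_tf-\eps\bar A:\nabla^2f\le C_K\eps$. We compare $f$ with the barrier $\sup_{B_\theta(v_0)}f_0+4K\theta^{-2}|v-v_0|^2+C_K\eps\theta^{-2}t$ and find
\begin{equation}\label{e:out}
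f(t,v_0)\le\sup_{B_\theta(v_0)}f_0+o(1).
\end{equation}

Now consider one cell. Let $\tilde f=f-C_K\eps t$, where $C_K\ge\sup\bar cf$. For $\ell\ge K+1$, set
\[
u_\ell=(\tilde f-\ell)_+\un_{B_3},\qquad\mu(\ell)=\big|\{(t,v)\in(0,t_c\wedge t^*)\times U:\ \tilde f>\ell\}\big| .
\]
The function $u_\ell$ vanishes at $t=0$ and, by \eqref{e:out}, outside $U^\theta$. Moreover,
\[
\int u_\ell\,\bar A:\nabla^2f=-\int\bar A\nabla u_\ell\cdot\nabla u_\ell-\tfrac12\int\bar c\,u_\ell^2\le0 .
\]
We test \eqref{e:gen} with $u_\ell$ and use \eqref{e:ell}:
\begin{equation}\label{e:stamp}
\sup_{t\le t^*}\int u_\ell^2\dd v+\int_0^{t_c\wedge t^*}\!\!\int\chi|\nabla u_\ell|^2\dd v\dd t\le CK^2\mu(\ell).
\end{equation}
In this step, $C$ depends on $\rho$, $U$ and $\tau$, but not on $K$ or $\eps$.

We have $\int_Uu_\ell^{7/3}\le\|u_\ell\|_{L^{12/5}(U)}^2\|u_\ell\|_{L^2}^{1/3}$. So Lemma \ref{l:sob} and \eqref{e:stamp} give
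\[
(\ell'-\ell)^{7/3}\mu(\ell')\le CK^{7/3}\mu(\ell)^{7/6}\qquad\text{for }\ell'>\ell\ge K+1 .
\]
Also $\mu(K+1)\le4\tau/K$, by the bound on the mass in $U$. Stampacchia's lemma \cite[Lemma II.B.1]{KS} yields $\mu(\ell)=0$ for
\[
\ell=K+1+CK\mu(K+1)^{1/14}\le K+1+CK^{13/14}.
\]
By \eqref{e:stamp}, $u_\ell$ then vanishes identically. Together with \eqref{e:out}, this gives $f\le2K$ everywhere, once $K$ is large and $\eps$ is small.

\paragraph{Step 3: long-range interactions.} Fix $v_0$ and let $\psi=\langle\cdot-v_0\rangle^{-\gs}$. With a fixed cutoff $\un_{B_3}\le\zeta_0\le\un_{B_4}$, set
\[
\tilde\psi=\psi+\sum_{c\in\mathcal Z}\zeta_0(\cdot-c)\,(\psi(c)-\psi).
\]
Then $C^{-1}\psi\le\tilde\psi\le C\psi$ and $|\nabla\tilde\psi|+|\nabla^2\tilde\psi|\le C\psi$, with $C$ absolute. Since $\tilde\psi$ is constant on each cell,
\[
\frac{\mathrm d}{\mathrm dt}\int f\tilde\psi=\eps\int f\,(\bar A:\nabla^2\tilde\psi+2\bar b\cdot\nabla\tilde\psi)\le C_K\eps .
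\]
Hence $\cP(f(t))\le C_*K$ with $C_*$ absolute. This closes the bootstrap.

\paragraph{Step 4: relaxation.} Before $t_c$ we have $D^\chi(f)>\eta$, by Lemma \ref{l:rigid}. So \eqref{e:step1} gives $t_c\le H/\eta<\tau$. Choose $E\in\cG$ with $\|f(t_c)-E\|_{L^q(U)}\le2\rho^2$. On $[t_c,\tau]$ we apply \eqref{e:slow} with $\Psi=|\cdot|^q$ and $\phi=E$. For small $\eps$ we get
\begin{equation}\label{e:close}
\|f(\tau)-E\|_{L^q(U)}\le3\rho^2 .
\end{equation}

\paragraph{Step 5: the next configuration.} The points of $\mathcal Z_1$ are at mutual distance at least $10$, and $f_1\le2\rho^{3-s}K\le K$. With $C$ absolute,
\[
\cP(f_1)\le\rho^{\gs-s}\sup_v\int|v-w|^{-\gs}f(\tau,w)\dd w\le C\rho^{\gs-s}K\le K .
\]
This is where we use $s<\gs$.

Since $f_0\le1$ on $B_{1/2}$, \eqref{e:out} gives $f(\tau)\le2$ on $B_{1/4}\setminus U^\theta$. By \eqref{e:gap}, $f_1\le2\rho^{3-s}\le1$ on $B_{1/2}(c_j/\rho)$.

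It remains to estimate $f_1(c_j/\rho+\cdot)-m'G$ in $L^q(B_4)$, with $m'$ from \eqref{e:gauss}. The rescaling multiplies $L^q$ norms by $\rho^{3-s-3/q}\le\rho^{-1}$. The contributions from $B_{4\rho}(c_j)$ are as follows.
\begin{itemize}
\item Replacing $f(\tau)$ by $E$ on $U$ costs at most $3\rho$, by \eqref{e:close}.
\item On $c_j+\rho P$, the error is at most $C\bar\rho\,|P|^{1/q-1}$, by \eqref{e:gauss}.
\item On the necks, the rescaled $E$ is at most $3/|P|$ and has mass at most $\rho^{3-s}$. It contributes at most $(3/|P|)^{1-1/q}\rho^{(3-s)/q}$.
\item The layer $U^\theta\setminus U$ contributes $o(1)$, and the complement of $U^\theta$ at most $C\rho^{3-s}$.
\end{itemize}
Apart from $o(1)$, each term is a positive power of $\rho$ times a power of $\lambda$. So the sum is at most $\delta=\lambda^{-2}$, provided $\rho$, and then $\eps$, is small enough.
\end{proof}

\subsection{Proof of Theorem A}

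Choose $0\le f_0\in C_c^\infty(P)$ with $\|f_0-G\|_{L^q}\le\delta/2$, and let $\mathcal Z_0=\{0\}$. Take $K\ge2(\|f_0\|_{L^\infty}+\cP(f_0))$ large enough for Proposition \ref{p:gen}. Iterating the proposition gives $K$-configurations $(f_n,\mathcal Z_n)$, kernels $k_n$, and solutions $g_n$ on $[0,\tau]$ with $g_n(0)=f_n$. Set
\[
\kappa=\rho^{|\gamma|-s},\qquad T_n=\tau\frac{1-\kappa^n}{1-\kappa},\qquad T=\frac\tau{1-\kappa}.
\]
For $T_n\le t<T_{n+1}$, define
\[
f(t,v)=\rho^{-n(3-s)}g_n\Big(\frac{t-T_n}{\kappa^n},\frac v{\rho^n}\Big),\qquad k(t,v,w)=k_n\Big(\frac{t-T_n}{\kappa^n},\frac v{\rho^n},\frac w{\rho^n}\Big).
\]
The pieces match at the times $T_n$. By the homogeneity of $a$, the function $f$ is a classical solution on $[0,T)$, and $\eps\le k\le65$. A linear change of time brings $k$ into the class \eqref{e:k}, with $\Lambda=65/\eps$. Since $g_n\le2K$, we have
\[
\|f(t)\|_{L^\infty}\le C(T-t)^{-(3-s)/(|\gamma|-s)} .
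\]

Consider the set
\[
\mathcal C=\Big\{10\sum_{n\ge1}j_n\rho^n\,e_3:\ 1\le j_n\le N_0\Big\}.
\]
It is a disjoint union of $N_0$ copies of itself scaled by $\rho$, so its dimension is $\ln N_0/\ln(1/\rho)\ge d$. Each $v_0\in\mathcal C$ is within distance $\rho^n$ of $\rho^n\mathcal Z_n$. Therefore $f(T_n)$ has mass at least $\rho^{ns}/4$ in $B_{5\rho^n}(v_0)$, and
\[
\int_{B_{5\rho^n}(v_0)}f(T_n,v)^2\dd v\ge c\,\rho^{n(2s-3)}\longrightarrow\infty .
\]
Thus $(T,v_0)\in\Sing[f]$.

For the last assertion, choose $s<\gs$ such that also $p<3/(3-s)$, and let $\mathcal M$ be a Maxwellian. The function $r^{3-s}\mathcal M(r\,\cdot)$ tends to $0$ uniformly as $r\to0$, and its potential $\cP$ is $O(r^{\gs-s})$. So for small $r$ we may start the construction from $f_0+r^{3-s}\mathcal M(r\,\cdot)$, with the same constants. After rescaling, the initial datum is $\mathcal M+r^{s-3}f_0(\cdot/r)$. Its distance to $\mathcal M$ in $L^p$ is $Cr^{s-3+3/p}$, which tends to $0$. \qed

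\section{De Giorgi lemma and partial regularity}\label{s:partial}

\subsection{A priori bounds}

We regard $f=(f_i)$ as a single function on $\{1,\dots,S\}\times\R^3$. Integrals include the sum over the species, and $\partial$ stands for $m_i^{-1}\nabla$. We may assume that each species has positive mass. To treat both parts of Theorem B at once, we consider
\begin{equation}\label{e:visc}
\partial_tf=\partial\cdot J,\qquad J=\int k\,a(v-w)\,(f_*\partial f-f\,\partial f_*)\dd w+\nu\,\partial f,\qquad0\le k\le\Lambda,\quad0\le\nu\le1 .
\end{equation}
Here $f$ is either a classical solution of \eqref{e:mix}, or an approximate solution $f^n$ from Appendix \ref{a:approx} with $n$ large. Set
\[
e(t,v)=\frac{|\nabla f|^2}f+\int k\,ff_*\,a:(\partial\ln f-\partial\ln f_*)^{\otimes2}\dd w,\qquad p(t,v)=\int|v-w|^{-\gs}f_*\dd w .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:J}
|J|^2\le C(1+p)\,f\,e .
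\end{equation}

We use two facts from \cite[Lemma 2.1 and Proposition 2.2]{GIJV}; see also \cite{D}. Let $g$ have mass bounded above and below, and bounded energy and entropy. Let $a^{\rm out}$ be the kernel $a$ cut off in a small enough ball around the origin. Then:
\begin{itemize}
\item $a^{\rm out}*g\ge c\langle v\rangle^\gamma I$;
\item $\int\langle v\rangle^\gamma|\nabla g|^2/g\le C(1+D^{\rm out}(g))$, where $D^{\rm out}$ is the entropy dissipation for $a^{\rm out}$.
\end{itemize}
In both of our cases $k\,a\ge a^{\rm out}$. We apply the second fact to each $f_i$ and use the entropy inequality. We apply the first to $f_i\un_{f_i\le E}$, which carries half of the mass of $f_i$ when $E$ is large. For given $T$ and $v_0$ we obtain a constant $E$, independent of $n$, such that
\begin{equation}\label{e:apriori}
\begin{gathered}
\sup_{t<T}\int\langle v\rangle^2f\dd v+\int_0^T\!\!\int\langle v\rangle^\gamma e\dd v\dd t\le E,\\
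\int k\,a\,f_*\un_{f_*\le E}\dd w\ge E^{-1}I\quad\text{on }(0,T)\times B_1(v_0).
\end{gathered}
\end{equation}

\subsection{Local mass and long-range interactions}

\begin{lemma}\label{l:mass}
Let $\sigma\in(\gs,2)$. There is $\vartheta\in(0,\frac14)$, depending only on $\sigma$, such that the following holds. Let $0<r_0<1$, $r_0^2<t_0<T$ and $r_j=\vartheta^jr_0$. Assume that
\begin{equation}\label{e:small}
\int_{Q_{r_j}(t_0,v_0)}e\le r_j^\sigma\qquad\text{for }0\le j\le l .
\end{equation}
Then, with $r=r_l$ and $I=(t_0-r^2,t_0]$,
\[
\sup_I\int_{B_r(v_0)}f\le Cr^\sigma,\qquad\sup_I\int_{B_r(v_0)^c}\frac{f\dd w}{|w-v_0|^{\gs}}\le C,\qquad\int_I\Big(\int_{B_r(v_0)^c}\frac{|\nabla f|\dd w}{|w-v_0|^{\gs}}\Big)^2\dd t\le C .
\]
The constant $C$ depends on $\gamma,\Lambda,E,\sigma,r_0,v_0$ and the masses, but not on $l$ or $t_0$.
\end{lemma}

\begin{proof}
All balls are centered at $v_0$. Let $M_j$ be the supremum of $\int_{B_{r_j}}f$ over $(t_0-r_j^2,t_0]$. Fix $j<l$, and write $\operatorname{avg}$ for the mean over $(t_0-r_{j+1}^2,t_0]$. Let $\bar p(t)=\sup_{B_{r_j/2}}p$.

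Take a cutoff $\un_{B_{r_{j+1}}}\le\phi\le\un_{B_{2r_{j+1}}}$. By \eqref{e:J},
\[
\Big|\frac{\mathrm d}{\mathrm dt}\Big(\int f\phi^2\Big)^{1/2}\Big|\le\frac C{r_{j+1}}(1+\bar p)^{1/2}\Big(\int_{B_{r_j}}e\Big)^{1/2}.
\]
Integrating in time gives
\[
M_{j+1}\le2\operatorname{avg}\int_{B_{2r_{j+1}}}f+C\,r_j^\sigma\operatorname{avg}(1+\bar p).
\]
We apply the inequalities of Poincar\'e and Hardy to $\sqrt f$ in $B_{r_j}$, and split the exterior of this ball into annuli. With $C_1$ absolute, we find
\begin{align*}
\int_{B_{2r_{j+1}}}f&\le C_1\vartheta^3M_j+Cr_j^2\int_{B_{r_j}}e,\\
\bar p&\le Cr_j^{2-\gs}\int_{B_{r_j}}e+C\sum_{i\le j}r_i^{-\gs}M_i+C .
\end{align*}
Choose $\vartheta$ with $2C_1\vartheta^{3-\sigma}\le\frac12$. Then $x_j=M_j/r_j^\sigma$ satisfies
\[
x_{j+1}\le\tfrac12x_j+C+C\sum_{i\le j}r_i^{\sigma-\gs}x_i .
\]
Hence $\bar x_j=\max_{i\le j}x_i$ satisfies $\bar x_{j+1}\le C+C\sum_{i\le j}r_i^{\sigma-\gs}\bar x_i$. The series $\sum r_i^{\sigma-\gs}$ converges, so the discrete Gronwall lemma gives $M_j\le Cr_j^\sigma$ for $j\le l$. The first two estimates follow.

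For the third, the annulus $B_{r_i}\setminus B_{r_{i+1}}$ contributes at most $Cr_i^{-\gs}(M_ir_i^\sigma)^{1/2}\le Cr_i^{\sigma-\gs}$ to the $L^2(I)$ norm. The integral outside $B_{r_0}$ is at most
\[
C\Big(\int\langle w\rangle^\gamma\frac{|\nabla f|^2}f\Big)^{1/2}\Big(\int\langle w\rangle^{\gamma+4}f\Big)^{1/2}.
\]
This is bounded in $L^2(0,T)$ by \eqref{e:apriori}, since $\gamma+4<2$.
\end{proof}

\subsection{A De Giorgi lemma for measurable kernels}

\begin{lemma}\label{l:dg}
Let $g$ be a positive solution of \eqref{e:visc} for $-1<t\le0$, with the regularity of a classical solution. Set $\beta(t)=\int_{B_1^c}|w|^{-\gs}|\nabla g|\dd w$. Assume that, for some $Z\ge1$,
\[
\int k\,a\,g_*\un_{g_*\le1}\dd w\ge Z^{-1}I\ \text{ on }Q_1,\qquad\sup_t\int_{B_1^c}|w|^{-\gs}g\dd w\le Z,\qquad\int_{-1}^0\beta^2\dd t\le Z .
\]
There are $\eta\in(0,1)$ and $C$, depending only on $\gamma,\Lambda,Z$ and the masses, such that
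\[
\sup_t\int_{B_1}g+\int_{Q_1}\frac{|\nabla g|^2}g\le\eta\quad\Longrightarrow\quad\|g\|_{L^\infty_tL^6_v(Q_{1/4})}+\|\nabla g\|_{L^2(Q_{1/4})}\le C .
\]
\end{lemma}

\begin{proof}
For $j\ge0$, let $R_j=\frac14+2^{-j-2}$. For $-R_j^2<t\le0$, set
\[
y_j(t)=\int_{B_{R_j}}(g-2^j)_+,\qquad I_j(t)=\int_{B_{R_j}}\frac{|\nabla g|^2}g\un_{g>2^j},\qquad U_j=\sup y_j+\int_{-R_j^2}^0I_j\dd t .
\]
Set also $I_{-1}(t)=\int_{B_1}|\nabla g|^2/g$.

\paragraph{The truncated entropy.} Fix $j$, and let $\ell=\frac32\cdot2^j$ and $L=\ln_+(g/\ell)$. Take a cutoff $0\le\zeta\le1$ which equals $1$ on $Q_{R_{j+1}}$ and vanishes outside $Q_{R_j}$, with $|\nabla\zeta|^2+|\partial_t\zeta|\le C4^j$. Set
\[
Y=\zeta\,\partial L,\qquad W=L\,\partial\zeta,\qquad\Gamma(v)=\int k\,a\,\big(\zeta\,\partial g_*-\zeta_*\partial(g-\ell)_{+*}\big)\dd w .
\]
On the set $\{g>\ell\}$ we have $\zeta J=\int k\,a\,gg_*(Y-Y_*)\dd w-g\Gamma+\nu gY$. We symmetrize in $(v,w)$ and use Young's inequality:
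\[
-\int\zeta J\cdot(Y+2W)\le-\tfrac14\iint k\,gg_*\,a:(Y-Y_*)^{\otimes2}+C\int(1+p)g|W|^2+\int g\,\Gamma\cdot(Y+2W).
\]
Here $p$ is computed with $g$. Since $Y_*=0$ where $g_*\le1$, the double integral is at least $Z^{-1}\int g|Y|^2$. Testing the equation with $\zeta^2L$ therefore gives
\begin{equation}\label{e:trunc}
\frac{\mathrm d}{\mathrm dt}\int\zeta^2\big(gL-(g-\ell)_+\big)+\frac1{8Z}\int g|Y|^2\le C\int_{B_{R_j}\cap\{g>\ell\}}g\Big(|\Gamma|^2+4^j(1+p)(L+L^2)\Big).
\end{equation}

\paragraph{The drift.} We claim that, on $Q_{R_j}$,
\begin{equation}\label{e:drift}
|\Gamma|^2\le C\beta^2+C\sum_{i=-1}^j8^iI_i .
\end{equation}
The region $|w|>1$ contributes at most $C\beta$ to $|\Gamma|$. For $w\in B_1$, let $i(w)$ be the largest $i\le j$ with $w\in B_{R_i}$, and let $i(w)=-1$ if there is none. For $v\in B_{R_j}$ we have
\[
|\zeta-\zeta_*|\,|v-w|^{-\gs}\le C2^{i(w)} .
\]
Indeed, if $i(w)\ge j-1$ we use the Lipschitz bound on $\zeta$. Otherwise $|v-w|\ge2^{-i(w)-4}$.

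Call $w\in B_1$ \emph{high} if $i(w)=-1$ or $g_*>2^{i(w)+1}$, and \emph{low} otherwise. At a high point, either $\zeta_*=0$ or $g_*>\ell$. So the bracket in $\Gamma$ equals $(\zeta-\zeta_*)\partial g_*$. Since $\int_{B_1}g\le1$, the high points contribute at most $C\sum_{i=-1}^j2^iI_i^{1/2}$.

At a low point the bracket is at most $C|\nabla g_*|$. Splitting according to the dyadic size of $g$ gives
\[
\int_{\rm low}|\nabla g|^2\le I_{-1}+\sum_{i=0}^j2^{i+1}I_i .
\]
Since $|z|^{-\gs}\in L^2(B_2)$, the claim \eqref{e:drift} follows.

\paragraph{The superlinear term.} By the Sobolev inequality and interpolation, $g$ is bounded in $L^5_tL^{15/13}_v(Q_1)$. The Hardy--Littlewood--Sobolev inequality and the hypothesis on $B_1^c$ then give $\|p\|_{L^5(Q_{1/2})}\le C$.

The function $\varphi=(\sqrt g-2^{j/2})_+$ satisfies $\|\varphi\|^2_{L^{10/3}(Q_{R_j})}\le CU_j$. On $\{g>\ell\}$ we have $g(L+L^2)\le C\varphi^{8/3}$. By H\"older's inequality,
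\begin{equation}\label{e:super}
\int_{Q_{R_j}}(1+p)\,g\,(L+L^2)\le CU_j^{4/3}.
\end{equation}

\paragraph{The iteration.} We have $g\un_{g>\ell}\le3(g-2^j)_+$ and $gL-(g-\ell)_+\ge\ln\frac43\,(g-2^{j+1})_+$. Set $u_j(t)=y_j(t)+\int_{-R_j^2}^tI_j$. Then \eqref{e:trunc}--\eqref{e:super} imply
\[
u_{j+1}(t)\le C_2\int_{-R_j^2}^t\Big(\beta^2+\sum_{i=-1}^j8^iI_i\Big)y_j\dd t'+C_24^jU_j^{4/3}.
\]
Let $\omega(t)=\exp\big(2^7C_2\int_{-1}^t\beta^2\big)$, so that $1\le\omega\le\Omega:=e^{2^7C_2Z}$. We prove by induction that
\[
u_j(t)\le\eta\,2^{-6j}\omega(t).
\]
This holds for $j=0$. If it holds up to rank $j$, then $U_i\le2\eta\Omega2^{-6i}$ for $i\le j$, and
\[
u_{j+1}(t)\le\eta\,2^{-6j}\Big(2^{-7}\omega(t)+C\eta\Omega^2+C\eta^{1/3}\Omega^{4/3}\Big).
\]
For small $\eta$ this is at most $\eta\,2^{-6(j+1)}\omega(t)$, which closes the induction.

Finally, on $B_{1/4}$ we have $\int g^6\le C+C\sum_{j\ge0}2^{5j}y_j$ and $\int|\nabla g|^2\le I_{-1}+\sum_{j\ge0}2^{j+1}I_j$. The lemma follows.
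\end{proof}

\subsection{Partial regularity}

\begin{proof}[Proof of Theorem B]
In case (i), set $f^n=f$. In case (ii), let $f^n\to f$ be as in Appendix \ref{a:approx}, and fix any $T<\infty$. Let $e^n$ be the corresponding densities, extended by $0$ outside $(0,T)$. By \eqref{e:apriori}, a subsequence of $e^n\dd t\dd v$ converges vaguely to a Radon measure $\mu$ on $\R^4$.

Fix $\sigma\in(\gs,2)$, and let $Q_r^*(t,v)=[t-r^2,t+r^2]\times\overline{B_r(v)}$. Consider the set
\[
\Sigma_\sigma=\Big\{(t,v):\ \limsup_{r\to0}r^{-\sigma}\mu(Q^*_r(t,v))>0\Big\}.
\]
By Vitali's covering lemma, it is a countable union of sets of finite $\sigma$-dimensional parabolic Hausdorff measure. So $\dim\Sigma_\sigma\le\sigma$.

Let $(t_0,v_0)\notin\Sigma_\sigma$ with $0<t_0\le T$. Choose $r_0$ so small that $\mu(Q^*_{2r}(t_0,v_0))\le r^\sigma/2$ for all $r\le r_0$. Fix $l$ and set $r=r_l$. For large $n$, condition \eqref{e:small} holds for $f^n$ at every point $(t_1,v_0)$ with $t_1<T$ and $|t_1-t_0|\le r^2$. The function
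\[
g(t,v)=r^{3-\gs}f^n(t_1+r^2t,v_0+rv)
\]
solves an equation of the form \eqref{e:visc}. If $r^{3-\gs}E\le1$, then \eqref{e:apriori} and Lemma \ref{l:mass} show that $g$ satisfies the three hypotheses of Lemma \ref{l:dg}, with $Z$ independent of $l$. They also give
\[
\sup_t\int_{B_1}g+\int_{Q_1}\frac{|\nabla g|^2}g\le Cr^{\sigma-\gs}.
\]
We fix $l$ so large that the right-hand side is at most $\eta$. Then $f^n$ is bounded in $L^\infty_tL^6_v$, and $\nabla f^n$ in $L^2$, on $Q_{r/4}(t_1,v_0)$. These bounds are uniform in $n$ and $t_1$.

It follows that $f\in L^\infty_tL^6_v$ and $\nabla f\in L^2$ in the part $\{t<T\}$ of a neighborhood of $(t_0,v_0)$. Let $\Sigma$ be the relatively closed set of points where this property fails. We have shown that $\Sing[f]\subset\Sigma\subset\Sigma_\sigma$ for every $\sigma\in(\gs,2)$. Hence $\dim\Sing[f]\le\dim\Sigma\le\gs$.
\end{proof}

\begin{proof}[Proof of Corollary C]
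After a change of the unit of time, $k_{ij}\ge1$. Take the solution of Theorem B\,(ii) and the set $\Sigma$ above. Near a point outside $\Sigma$, each $f_i$ is a finite energy solution of $\partial_tf_i=\nabla\cdot(A_i\nabla f_i-b_if_i)$. Here $A_i$ is a linear combination of the $a*f_j$, and $b_i$ of the $(\nabla\cdot a)*f_j$. These coefficients are locally bounded, because $f\in L^\infty_tL^6_v$ locally and the mass is finite. Moreover $A_i$ is locally uniformly elliptic. So $f_i$ is locally H\"older continuous \cite{LSU}. Locally, $A_i$ and $b_i$ have one more derivative in $v$ than $f$, so smoothness in $v$ follows by differentiating the equation.
\end{proof}

\appendix
\section{Appendix: known facts on existence}

\subsection{The approximation scheme}\label{a:approx}

We use the scheme of \cite{V}, in the form given in \cite[Section 3.1]{GIJV}. The data are replaced by smooth positive functions with Gaussian decay, whose mass, energy and entropy converge. In \eqref{e:visc} we take $\nu=1/n$, and we replace $k$ by $k^n(t,v,w)X(n|v-w|)$. Here $k^n\in[1,\Lambda]$ is a symmetric mollification of $k$. The function $X$ is smooth and nondecreasing, with $X=0$ on $[0,\frac12]$ and $X=1$ on $[1,\infty)$.

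For fixed $n$, the coefficients and their derivatives in $v$ are bounded in terms of the mass. So there is a global smooth positive solution $f^n$. It satisfies the entropy inequality, and its energy grows by $O(t/n)$.

The passage to the limit is the usual one, and uses no regularity of $k$. By \eqref{e:J} and \eqref{e:apriori}, $\sqrt{f^n}$ is locally bounded in $L^2_tH^1_v$, and $J^n$ in $L^1$. By Aubin's lemma, a subsequence converges a.e. and in $L^1_{\rm loc}$. The functions $\sqrt{|v-w|^{-\gs}f^nf^n_*}$ then converge in $L^2_{\rm loc}$, as in \cite[Section 3.1]{GIJV}. Since $k^n\to k$ boundedly and a.e., the fluxes converge weakly and \eqref{e:H} holds in the limit.

It remains to check that energy is conserved. Test the equation with $m_i|v|^2X(|v|/R)$, symmetrize, and use the Cauchy--Schwarz inequality with the dissipation. The collisions change the corresponding integral by at most
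\[
C\Big(\int_0^T\!\!\iint_{|v|+|w|\ge R/2}|v-w|^{\gamma+4}f^nf^n_*\Big)^{1/2}\le C_TR^{-\gs/2}.
\]
So the energy is uniformly integrable at infinity, and the limit is an H-solution.

\subsection{Local classical solutions}

\begin{lemma}\label{l:local}
Let $k=\eps+\sum_c\chi_c(v)\chi_c(w)|v-w|^{-\gamma}$, where $\eps>0$, the sum is finite, and $0\le\chi_c\in C_c^{1,1/2}(\R^3)$. Let $f_0\ge0$ be nonzero, bounded and continuous, with finite mass and energy. Then there is a classical solution with datum $f_0$ on an interval $[0,t_0]$, and
\[
\|f(t)\|_{L^\infty}\le\|f_0\|_{L^\infty}+Ct,\qquad\cP(f(t))\le\cP(f_0)+Ct .
\]
The numbers $t_0>0$ and $C$ depend only on $k$ and on upper bounds for $\|f_0\|_{L^1}$ and $\|f_0\|_{L^\infty}$.
\end{lemma}

\begin{proof}
We use the scheme above, cutting off only the part $\eps a$ of the kernel and mollifying the $\chi_c$. In nondivergence form, all the coefficients are bounded by $C(1+\|f^n\|_{L^1}+\|f^n\|_{L^\infty})$, uniformly in $n$. The maximum principle gives $t_0$ and the first bound. Testing with $\langle\cdot-v_0\rangle^{-\gs}$ gives the second.

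The diffusion matrix is locally uniformly elliptic. So the De Giorgi--Nash estimates \cite{LSU} show that the limiting H-solution is locally H\"older continuous for $t>0$, and continuous up to $t=0$. The coefficients are then locally H\"older continuous. Schauder's estimates and the strong maximum principle show that the solution is classical.
\end{proof}

\end{document}
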